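\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\by}{\boldsymbol y}
\newcommand{\bn}{\mathbf n}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title[Oberlin's condition and Fourier restriction]{Sufficiency of Oberlin's condition for Fourier restriction to semialgebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the $L^p\to L^q$ Fourier restriction estimates with $q>8n^4$, endpoints included, for every semialgebraic measure on $\R^n$. Such an estimate holds if and only if $\mu(K)\lesssim |K|^{q/p'}$ for all convex sets $K$. No curvature hypothesis is made, and the bounds are uniform in families. As a corollary, polynomial submanifolds of every dimension and codimension, equipped with Gressman's affine measure, satisfy scale-invariant restriction estimates whose constants depend on the submanifold only through its degree.
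\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and $1\le d\le n$. Let $\Phi:\R^d\to\R^n$ and $w:\R^d\to[0,\infty)$ be semialgebraic, not necessarily continuous, and let $\mu$ be the image of $w(x)\,dx$ under $\Phi$. Hausdorff measure on any $d$-dimensional real algebraic variety has this form. We ask for which exponents the restriction inequality
\begin{equation}\label{restriction}
\|\widehat f\|_{L^q(\mu)}\le C\|f\|_{L^p(\R^n)}
\end{equation}
holds for all Schwartz functions $f$. Knapp's example shows that it is necessary to have
\begin{equation}\label{oberlin}
\mu(K)\le C'|K|^{\alpha}\quad\text{for all compact convex }K\subset\R^n,
\end{equation}
where $\alpha=q/p'$, $p'$ is the exponent dual to $p$, and $|K|$ is Lebesgue measure.

Condition \eqref{oberlin} was put forward by D.~Oberlin \cite{Ob00,Ob03} as an affine-invariant substitute for curvature, and it is a basic problem to decide when it is also sufficient. The best understood case is affine arclength on curves, which was studied by Sj\"olin \cite{Sj}, Drury and Marshall \cite{DM}, and Dendrinos and Wright \cite{DW}, among others. For polynomial curves the final result is due to Stovall.

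\begin{theoremA}[\cite{St}]
Let $\Phi:\R\to\R^n$ be a polynomial and $w=|\det(\Phi',\dots,\Phi^{(n)})|^{2/(n^2+n)}$. Then \eqref{restriction} holds whenever
\[
p'=\frac{n^2+n}{2}\,q\qquad\text{and}\qquad q>\frac{n^2+n+2}{n^2+n},
\]
with a constant depending only on $n$, $q$ and the degree of $\Phi$.
\end{theoremA}

For affine surface measure on hypersurfaces, Oberlin \cite{Ob12} obtained uniform estimates on part of the critical line under multiplicity hypotheses; see also Carbery and Ziesler \cite{CZ} and Li \cite{Li}. For Euclidean surface measure, Ikromov and M\"uller \cite{IM} found the sharp estimates with $q=2$ for surfaces of finite type in $\R^3$, through a detailed analysis of Newton polyhedra. In the intermediate dimensions $1<d<n-1$, Gressman \cite{Gr19} constructed a canonical affine measure and proved that it satisfies \eqref{oberlin} with the largest possible $\alpha$. To our knowledge it has remained open whether this measure satisfies a nontrivial restriction estimate on the line $q=\alpha p'$ for a general polynomial submanifold. The sharp results that we know in those dimensions concern particular classes, such as the quadratic and monomial surfaces of \cite{GO,CMP,BGZZ}.

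We show that \eqref{oberlin} is sufficient for all semialgebraic measures as soon as $q$ exceeds a threshold depending only on $n$. To express uniformity, call $(\mu_b)_{b\in B}$ a \emph{semialgebraic family} if $B$ is a semialgebraic set and the defining functions $\Phi_b(x)$ and $w_b(x)$ are semialgebraic in $(b,x)$.

\begin{theorem}\label{main}
Let $(\mu_b)_{b\in B}$ be a semialgebraic family of measures on $\R^n$, let $1<p\le2$, and let $8n^4<q<\infty$. Then \eqref{restriction} holds for all $\mu_b$ with a constant independent of $b$ if and only if \eqref{oberlin} holds for all $\mu_b$ with $\alpha=q/p'$ and a constant independent of $b$.
\end{theorem}

The threshold does not depend on $\alpha$, on the degrees of $\Phi$ and $w$, or on their singularities. We have not optimized it, and we make no claim for smaller $q$. Some threshold is needed, since for the sphere the equivalence fails when $q\le 2n/(n+1)$. Some regularity of the measure is needed too. A product of $n$ middle-thirds Cantor measures satisfies \eqref{oberlin} for some $\alpha>0$, but its Fourier transform does not tend to zero, so \eqref{restriction} fails for all $p>1$.

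We now describe the affine measure, in a form equivalent up to constants to that of \cite{Gr19}. Let $\kappa$ be the least value of $|\beta_1|+\dots+|\beta_n|$ over $n$-tuples of distinct nonzero multiindices in $d$ variables, and set
\begin{equation}\label{affine}
w_\Phi(x)=\inf_{|\det L|=1}\ \max_{\beta_1,\dots,\beta_n}
\Big|\det\big(\partial_y^{\beta_i}[\Phi(x+Ly)]\big|_{y=0}\big)_{i=1}^n\Big|^{d/\kappa}.
\end{equation}
Here $L$ is a real $d\times d$ matrix, and the maximum is over the tuples that attain $\kappa$. Up to constants, $w_\Phi\,dx$ is affine arclength if $d=1$ and affine surface measure if $d=n-1$.

\begin{corollary}\label{cor}
Let $\Phi:\R^d\to\R^n$ be a polynomial map, let $8n^4<q<\infty$, and let $p'=\kappa q/d$. Then
\[
\Big(\int_{\R^d}|\widehat f(\Phi(x))|^q\,w_\Phi(x)\,dx\Big)^{1/q}\le C\|f\|_{L^p(\R^n)},
\]
where $C$ depends only on $d$, $n$, $q$ and the degree of $\Phi$.
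\end{corollary}

For curves and hypersurfaces the results cited above reach smaller $q$, so the new cases of the corollary are $1<d<n-1$. Theorem \ref{main} also covers Euclidean surface measure in every codimension, including submanifolds whose affine measure vanishes identically.

Our argument bears some resemblance to the method of Gilula, Gressman and Xiao \cite{GGX} for multilinear oscillatory integrals. They arrange that a sum is comparable to its dominant term, deduce a lower bound for a derivative in some choice of variables, and estimate in those variables with the others frozen. In their work a nondegeneracy hypothesis on the Newton polyhedron rules out cancellation. We rule it out by centering the expansion at a well-chosen point of a random sample from the measure (Proposition \ref{eliminate}). This gives a lower bound for a Jacobian at all but boundedly many sample points.

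Our single variable estimate rests on Guth's visibility theorem \cite{Gu}, which we use in the manner of Zhang \cite{Zh} and Zorin-Kranich \cite{ZK}. Gressman \cite{Gr21} applied related ideas to Radon-like operators. This step relies on B\'ezout's theorem, which is why we do not treat real analytic data. The counting of exceptional sample points is modeled on Clarkson and Shor \cite{CS}. The passage from convolution powers to restriction is classical; see Christ \cite{Ch}.

\section{Notation and preliminaries}\label{prelim}

We use the following conventions.
\begin{itemize}
\item Parameters are written as subscripts, and derivatives are taken in $x\in\R^d$. Implicit constants may depend on the families and exponents under discussion, but not on the values of the parameters.
\item For a map $v$ from $\R^d$ to a Euclidean space, $J(v)$ is the largest absolute value of a $d\times d$ minor of $Dv$. If $d=0$, then $J(v)=1$.
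\item We write $g\prec h$ at $x$ if $|Dg(x)v|\lesssim|Dh(x)v|$ for all $v\in\R^d$. The rows of $Dg(x)$ are then bounded linear combinations of those of $Dh(x)$. If $h$ has boundedly many components, it follows that $J(u,g)\lesssim J(u,h)$ at $x$ for every map $u$.
\item The \emph{degree} of a semialgebraic function is the least degree of a nonzero polynomial vanishing on its graph. It is bounded in a semialgebraic family.
\item Functions are set equal to zero where they are not defined.
\end{itemize}
We use cell decomposition and its standard consequences \cite{vdD} freely. In particular, for almost every $x$, a given semialgebraic function is $C^1$ near $x$, and it vanishes near $x$ if it vanishes at $x$.

The next lemma turns \eqref{oberlin} into a pointwise bound. The matrix $A$ in it describes the shape of a convex set. The essential feature is that the auxiliary map $\Gamma_i$ depends neither on $A$ nor on $x_i$.

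\begin{lemma}\label{key}
Suppose that a semialgebraic family satisfies \eqref{oberlin} uniformly, for some $\alpha>0$. Then there are a constant $C$ and a semialgebraic family of maps $\gamma_{b,\by}:\R^d\to[-2,2]^{M_0}$, where $b\in B$ and $\by\in(\R^d)^{2n^2}$, with the following property.

Fix $b\in B$, an integer $k\ge2$, and a finite set $\mathcal A$ of invertible upper triangular $n\times n$ matrices. Given $\bx=(x_1,\dots,x_k)\in(\R^d)^k$, let $\Gamma_i$ be the map which lists all $\gamma_{b,\by}$ with $\by=(x_{j_1},\dots,x_{j_{2n^2}})$ and $j_1,\dots,j_{2n^2}\ne i$. Call $i$ \emph{good for} $A$ if
\begin{equation}\label{good}
w_b(x_i)\le C|\det A|^{-\alpha}J(A\Phi_b,\Gamma_i)(x_i).
\end{equation}
Then for almost every $\bx$ there is a collection of at most $Ck^{2n^4+n^2}$ subsets of $\{1,\dots,k\}$, each with at most $C$ elements, such that for each $A\in\mathcal A$ one of these subsets contains all indices that are not good for $A$.
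\end{lemma}

The proof uses the preparation theorem of Lion and Rolin \cite{LR}. The semialgebraic version below is the case of algebraic functions in D.~J.~Miller's theorem \cite{DMi}.

\begin{lemma}\label{prep}
Let $f(y,s)$ be a semialgebraic function on $\R^m\times\R$. There is a finite partition into semialgebraic cells, on each of which either $f$ is a function of $y$ alone, or $s\neq\theta(y)$ and
\[
f=\rho_0\,U(\rho_1,\dots,\rho_\ell),\qquad \rho_j=c_j(y)|s-\theta(y)|^{r_j}.
\]
Here $\theta$ and the $c_j$ are semialgebraic, the $r_j$ are rational, $\rho_1,\dots,\rho_\ell$ are bounded on the cell, and $U$ is positive and analytic near the closure of the range of $(\rho_1,\dots,\rho_\ell)$.
\end{lemma}

We need two more facts of this kind. The first is that $k$ polynomials of bounded degree on $\R^e$ realize $O(k^e)$ sign patterns \cite{PR}. For the second, which serves only to allow irrational $\alpha$, call a set or function \emph{power definable} if it is definable in the real field expanded by the functions $s\mapsto s^r$, $r\in\R$. By C.~Miller's theorem \cite{CMi}, a power definable function of $\lambda$ that tends to zero as $\lambda\to\infty$ is $O(\lambda^{-\epsilon})$ for some $\epsilon>0$.

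Our analytic input is the visibility theorem of Guth \cite{Gu}; see also Carbery and Valdimarsson \cite{CV}. We write $Z_P$ for the real zero set of a polynomial $P$ and $\bn$ for its unit normal, which is defined $\mathcal H^{n-1}$-almost everywhere.

\begin{lemma}\label{guth}
Let $\mathcal Q$ be a finite nonempty set of unit lattice cubes in $\R^n$ and let $\lambda\ge1$. There is a probability measure $\sigma$ on the nonzero polynomials of degree at most $C_n\lambda(\#\mathcal Q)^{1/n}$ such that, for every $Q\in\mathcal Q$, the seminorm
\[
\|v\|_Q=\int\!\!\int_{Z_P\cap\overline Q}|v\cdot\bn|\,d\mathcal H^{n-1}\,d\sigma(P)
\]
satisfies $|\{v:|v|\le1,\ \|v\|_Q\le1\}|\le C_n\lambda^{-n}$.
\end{lemma}

Section \ref{keyproof} contains the proof of Lemma \ref{key}. In Section \ref{onevar} we integrate the Jacobian in \eqref{good} with respect to $x_i$. Section \ref{sums} combines the two results to control the distribution of a sum of independent points, and Section \ref{final} deduces the theorem and its corollary.

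\section{Proof of Lemma \ref{key}}\label{keyproof}

We first prove a version of \eqref{good} in which the auxiliary map may depend on $A$. We then remove that dependence, one parameter at a time.

\subsection{From convex sets to Jacobians}

We shall use the following observation twice. Given $Y\subset\R^d$ and $\delta>0$, define
\begin{equation}\label{erode}
Y^0=Y,\qquad Y^i=\{x:x+[-\delta,\delta]e_i\subset Y^{i-1}\}\quad(1\le i\le d).
\end{equation}
A segment parallel to $e_i$ that lies in $Y^{i-1}\setminus Y^i$ has length at most $2\delta$. If $Y$ contains no translate of $[-\delta,\delta]^d$, then $Y^d$ is empty, so the sets $Y^{i-1}\setminus Y^i$ partition $Y$.

\begin{proposition}\label{certificate}
Let $u_t:\R^d\to\R^n$ and $w_t:\R^d\to[0,\infty)$ be semialgebraic in $(t,x)\in\R^m\times\R^d$. Let $T\subset\R^m$ be power definable, and suppose that
\begin{equation}\label{unit}
\sup_{t\in T,\ z\in\R^n}\ \int_{\{|u_t-z|\le1\}}w_t\,dx<\infty.
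\end{equation}
Then there is a bounded vector-valued map $g_t(x)$, semialgebraic in $(t,x)$, such that for each $t\in T$ we have $w_t\lesssim J(u_t,g_t)$ almost everywhere.
\end{proposition}

\begin{proof}
We use induction on $d$. The case $d=0$ is immediate. From now on we usually suppress $t$. All partitions and changes of variables will be semialgebraic in $(t,x)$.

Three reductions are available. First, we may partition $\R^m\times\R^d$ into finitely many pieces, restrict $w$ to each, and list the resulting maps $g$ together. Pieces whose fibers over $T$ are null may be discarded. Second, we may change variables in $x$ on a piece, transforming $w$ as a density. Third, we may replace $u$ on a piece by a map $\tilde u$ for which $u-\tilde u$ is bounded. This preserves \eqref{unit}, and $J(\tilde u,g)\lesssim J(u,u-\tilde u,g)$.

\smallskip
\emph{Step 1: making $u$ independent of one variable.} Let $v=(u,x/(1+|x|))$, so that $J(v)>0$ almost everywhere. Partition according to which $d$ components of $v$ give the largest minor. These components define a local diffeomorphism whose fibers are finite, and hence of bounded size. After a further partition they are injective. We pass to the interior of each piece for fixed $t$ and take them as new coordinates, again called $x$. On the piece, $v$ is now $C^1$ and $J(v)=1$. By Cramer's rule all entries of $Du$ are at most $1$ in absolute value.

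Let $C_0$ be a large constant. Where $w\le C_0$, the conclusion holds with $g$ equal to the last $d$ components of $v$. Let $Y$ be the part of the piece where $w>C_0$. If $Y$ contained a translate of $[-1,1]^d$, then $u$ would map this cube into a ball of bounded radius. For $t\in T$ and large $C_0$ this contradicts \eqref{unit}.

By \eqref{erode}, cell decomposition and a relabeling of coordinates, we may therefore write $x=(x',s)\in\R^{d-1}\times\R$ and assume that $w$ is supported in a band
\[
\theta_1(x')<s<\theta_2(x'),\qquad \theta_2-\theta_1\le2,
\]
on which $|\partial_su|\lesssim1$. On this band $u$ is within bounded distance of $u(x',(\theta_1+\theta_2)/2)$. So we may assume that $u=u(x')$.

\smallskip
\emph{Step 2: removing that variable.} Apply Lemma \ref{prep} to $w$, partition again, and use $|s-\theta(x')|$ as the last coordinate. This reduces us to the case in which $w$ is supported in a band $s_0(x')<s<s_1(x')$, with $0\le s_0<s_1<\infty$, and
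\[
w\sim c(x')s^r,\qquad c>0,\quad r\in\mathbb Q.
\]
If $r\le-1$, then \eqref{unit} forces $s_0>0$ for almost every $x'$, so we may assume $s_0>0$. Put $\Lambda=s_1/s_0\in(1,\infty]$. After one more partition, exactly one line of the following table applies. It defines $W(x')$ and $g_0(x',s)$, with a rational $\epsilon>0$ to be chosen.
\[
\begin{array}{lll}
\Lambda\le2: & W=cs_0^r(s_1-s_0),\quad & g_0=(s-s_0)/(s_1-s_0);\\[2pt]
\Lambda>2,\ r>-1:\quad & W=cs_1^{r+1}, & g_0=(s/s_1)^{r+1};\\[2pt]
\Lambda>2,\ r<-1: & W=cs_0^{r+1}, & g_0=(s/s_0)^{r+1};\\[2pt]
\Lambda>2,\ r=-1: & W=c\Lambda^{\epsilon}, & g_0=(s/s_1)^{\epsilon}.
\end{array}
\]
In each case $0\le g_0\le1$ and $w\lesssim W|\partial_sg_0|$.

Suppose that $(u,W)$ satisfies \eqref{unit} on $\R^{d-1}$. By induction, $W\lesssim J(u,g)$ on $\R^{d-1}$ for a bounded $g(x')$. Since $u$ and $g$ do not depend on $s$, we obtain $w\lesssim J(u,g,g_0)$ on $\R^d$, as required. In the first three cases $W\sim\int w\,ds$, so $(u,W)$ does satisfy \eqref{unit}.

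\smallskip
\emph{Step 3: the logarithmic case.} In the last case, let $c_z$ be the restriction of $c$ to $\{|u-z|\le1\}$. We know that
\begin{equation}\label{logbound}
\int c_z\log\Lambda\,dx'\lesssim1\qquad(t\in T,\ z\in\R^n),
\end{equation}
and we must replace $\log\Lambda$ by $\Lambda^\epsilon$. By a dyadic decomposition in $\Lambda$, it suffices to prove
\begin{equation}\label{tail}
\int_{\{\Lambda>\lambda\}}c_z\,dx'\lesssim\lambda^{-2\epsilon}\qquad(\lambda\ge2).
\end{equation}

Apply the inductive hypothesis to the zero map and the weight $c_z$, with parameter set $T\times\R^n$. It gives $c_z\lesssim J(h)$ for a bounded map $h$. As in Step 1, partition and take as coordinates the $d-1$ components of $h$ with the largest minor. On each piece, the transformed weight $c_z$ is bounded outside a null set and is supported in a fixed cube.

The contribution of a piece to \eqref{tail} is thus the volume of the part $Y_{t,z,\lambda}$ of
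\[
\{(x',y):\Lambda(x')>\lambda,\ 0<y<c_z(x')\}
\]
that lies in a fixed cube of $\R^d$. Let $\delta(\lambda)$ be the supremum of the half-sides of the axis-parallel cubes contained in some $Y_{t,z,\lambda}$ with $t\in T$ and $z\in\R^n$, or zero if there are none. This function is power definable, and $\delta(\lambda)^d\lesssim1/\log\lambda$ by \eqref{logbound}. Hence $\delta(\lambda)\lesssim\lambda^{-2\epsilon}$ for some rational $\epsilon>0$.

For any $\delta>\delta(\lambda)$, the construction \eqref{erode} splits $Y_{t,z,\lambda}$ into $d$ sets. The $i$th set meets each line parallel to $e_i$ in boundedly many intervals of length at most $2\delta$. By Fubini's theorem, $|Y_{t,z,\lambda}|\lesssim\delta(\lambda)$. This proves \eqref{tail}.
\end{proof}

\subsection{Dominant terms and the removal of parameters}

\begin{proposition}\label{eliminate}
Let $g_{t,a}(x)$ be a bounded vector-valued map, semialgebraic in $(t,a,x)\in\R^m\times\R^e\times\R^d$, where $e\ge1$. There is a semialgebraic family $\gamma_{t,\by}:\R^d\to[-2,2]^{M_0}$, $\by\in(\R^d)^{2e}$, such that for every $t$ and $k$ one can choose sets $X(a,\bx)\subset\{1,\dots,k\}$, for $a\in\R^e$ and $\bx\in(\R^d)^k$, with the following properties. The constants are independent of $k$.
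\begin{enumerate}
\item[(i)] $\#X(a,\bx)\lesssim1$.
\item[(ii)] For fixed $\bx$, the set $X(a,\bx)$ takes $O(k^{e(2e+1)})$ values as $a$ varies.
\item[(iii)] For fixed $a$, almost every $\bx$, and every $i\notin X(a,\bx)$, we have $g_{t,a}\prec(\gamma_{t,\by})_{\by}$ at $x_i$. Here $\by$ runs over the $2e$-tuples of points $x_j$ with $j\in X(a,\bx)$.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $e=1$. We shall select certain indices, always breaking ties in favor of the smallest, and $X$ will be the set of selected indices. Fix $t$ and $a$. The functions that we evaluate at $x_i$, for $i\notin X$, belong to a finite list of semialgebraic functions determined by the points $x_j$ with $j\neq i$. By Fubini's theorem we may assume that each is $C^1$ near $x_i$, and vanishes near $x_i$ if it vanishes there. This applies to the characteristic functions of cells as well.

Apply Lemma \ref{prep} to each component of $g$, with $a$ as the distinguished variable. Because $g$ is bounded, the factors $\rho_0$ are bounded too. We obtain a finite list of functions
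\[
\rho(x)=c_t(x)\,|a-\theta_t(x)|^r,
\]
each bounded on its own cell. A function independent of $a$ is included as the case $r=0$. At $x_i$ we have $g\prec(\rho)_\rho$, where only those $\rho$ whose cells contain $(t,x_i,a)$ are listed.

Fix one $\rho$, and suppose $r\ne0$. Select an index $l$ that minimizes $|a-\theta(x_l)|$, and write
\[
a-\theta(x)=\sigma+\eta(x),\qquad \sigma=a-\theta(x_l),\qquad \eta(x)=\theta(x_l)-\theta(x).
\]
At every sample point, minimality gives $|\sigma|\le|\sigma+\eta|$, and hence $|\eta|\le2|\sigma+\eta|$. So the sum is comparable to its dominant term:
\begin{equation}\label{dominant}
\tfrac12\max(|\sigma|,|\eta|)\le|\sigma+\eta|\le2\max(|\sigma|,|\eta|).
\end{equation}
Let $(t,x_i,a)$ lie in the cell of $\rho$, so that $\sigma+\eta(x_i)\neq0$. According to whether $\sigma$ or $\eta$ dominates at $x_i$, write
\[
\rho=c|\sigma|^r\,|1+\eta/\sigma|^r\qquad\text{or}\qquad \rho=c|\eta|^r\,|1+\sigma/\eta|^r.
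\]
By \eqref{dominant}, the base of the last factor lies in $[1/2,2]$ at $x_i$. In the first case $c|\sigma|^r$ and $\eta/\sigma$ are therefore bounded at $x_i$, and $\rho\prec(c|\sigma|^r,\eta/\sigma)$. In the second case the same holds for $c|\eta|^r$ and $\sigma/\eta$.

Each of these four functions is a product $\lambda R(x)$, where $(\lambda,R)$ is one of
\[
(|\sigma|^r,c),\qquad(\sigma^{-1},\eta),\qquad(1,c|\eta|^r),\qquad(\sigma,\eta^{-1}).
\]
If $r=0$, we use the single pair $(1,c)$ and select $l=1$. Once $l$ is given, the parameter $a$ appears only in the constant $\lambda$. The pairs used at $x_i$ satisfy $|\lambda R(x_i)|\le C_1$, with a uniform constant $C_1$.

For each pair, select an index $j$ that maximizes $|R(x_j)|$ subject to $|\lambda R(x_j)|\le C_1$. If no index is eligible, take $j=1$. Suppose the pair is used at $x_i$. Then $|R(x_i)|\le|R(x_j)|$. If $R(x_i)=0$, then $R$ vanishes near $x_i$. Otherwise $|\lambda|\le C_1/|R(x_j)|$. In both cases
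\[
\lambda R\prec\chi\big(R(\cdot)/R(x_j)\big)\quad\text{at }x_i,\qquad\text{where }\chi(s)=\max(-2,\min(2,s)).
\]
Let $\gamma_{t,y,y'}$ list all the functions $\chi(R(\cdot)/R(y'))$, with $R$ formed using $y$ in place of $x_l$. This gives (i) and (iii) for $e=1$.

For general $e$, apply this construction to the last coordinate of $a$, treating the others as part of $t$. The result is a bounded semialgebraic map that depends on one fewer coordinate of $a$ and on two points. For each of the boundedly many selected pairs of points, apply the construction to that map and the next coordinate of $a$, and continue. After $e$ stages we have $\gamma_{t,\by}$. Let $X$ consist of all indices selected at any stage. Then (i) and (iii) hold.

Each selection is made by comparing candidate indices two at a time, given at most $2e-1$ earlier selections. Each comparison is one of boundedly many fixed semialgebraic conditions on $t$, $a$ and at most $2e+1$ sample points. For fixed $t$ and $\bx$, the set $X(a,\bx)$ is therefore determined by the signs of $O(k^{2e+1})$ polynomials of bounded degree in $a\in\R^e$. The bound on sign patterns from Section \ref{prelim} gives (ii).
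\end{proof}

To prove Lemma \ref{key}, apply Proposition \ref{certificate} to the map $A\Phi_b$ and the weight $|\lambda|w_b$, with $A$ upper triangular and
\[
T=\{(b,A,\lambda):b\in B,\ \det A\ne0,\ \lambda=|\det A|^\alpha\}.
\]
Hypothesis \eqref{unit} is \eqref{oberlin} for the ellipsoids $\{\xi:|A\xi-z|\le1\}$. We obtain a bounded semialgebraic $g$ such that, for all parameters in $T$,
\[
w_b\lesssim|\det A|^{-\alpha}J(A\Phi_b,g_{b,A,\lambda})\quad\text{almost everywhere}.
\]
The pair $(A,\lambda)$ has $n(n+1)/2+1\le n^2$ coordinates. After adding dummy coordinates, we may apply Proposition \ref{eliminate} with $t=b$, $a=(A,\lambda)$ and $e=n^2$. If $i\notin X(a,\bx)$, the boundedly many functions in (iii) are all components of $\Gamma_i$, so \eqref{good} holds. Since $\mathcal A$ is finite, only a null set of $\bx$ has been excluded. Properties (i) and (ii) give the remaining assertions. \qed

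\section{Single variable estimates}\label{onevar}

Let $G\subset\R^n$ be the union of a finite nonempty set $\mathcal Q$ of half-open dyadic cubes of equal size. The next lemma attaches to each cube an ellipsoid of volume $O(|G|)$. Measured with these ellipsoids, the part of a semialgebraic submanifold that lies in $G$ has bounded volume. It is a variant of the estimates in \cite{Zh,ZK}.

\begin{lemma}\label{single}
There are invertible upper triangular matrices $A_Q$, $Q\in\mathcal Q$, with $|\det A_Q|^{-1}\le C_n|G|$ and the following property. If $\Psi:\R^d\to\R^n$ and $\Gamma:\R^d\to[-2,2]^M$ are semialgebraic, and $M\ge1$, then
\begin{equation}\label{singleeq}
\sum_{Q\in\mathcal Q}\int_{\Psi^{-1}(Q)}J(A_Q\Psi,\Gamma)\,dx\le CM^d.
\end{equation}
Here $C$ depends only on $n$, $d$ and the largest degree of a component of $\Psi$ or $\Gamma$.
\end{lemma}

\begin{proof}
After a dilation the cubes have side $1$. Apply Lemma \ref{guth} with $\lambda$ so large that $\Delta:=\lambda|G|^{1/n}\ge\#\mathcal Q$. Multiply every polynomial by the equations of the $n$ coordinate hyperplanes through the center of each cube. The degrees are then $O(\Delta)$, the seminorms have not decreased, and $\|v\|_Q\ge|v|$. Hence the unit ball of the norm $\Delta^{-1}\|\cdot\|_Q$ has volume $O(|G|)$. By John's theorem and the $QR$ factorization, there is an upper triangular $A_Q$ with
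\[
|A_Qv|\le \Delta^{-1}\|v\|_Q\le\sqrt n\,|A_Qv|.
\]
In particular $|\det A_Q|^{-1}\lesssim|G|$. By the first inequality and the Hahn--Banach theorem, each row of $A_Q$ has the form
\begin{equation}\label{rows}
\Delta^{-1}\int\!\!\int_{Z_P\cap\overline Q}h(P,\zeta)\,\bn(\zeta)\,d\mathcal H^{n-1}(\zeta)\,d\sigma(P),\qquad|h|\le1.
\end{equation}

There are $O(M^d)$ minors in \eqref{singleeq}, so it suffices to bound the contribution of each by $O(1)$. Fix one. Say it involves $j$ components of $A_Q\Psi$ and a list $\Gamma'$ of $d-j$ components of $\Gamma$. By \eqref{rows} and the multilinearity of the determinant, it is enough to show that for any nonzero polynomials $P_1,\dots,P_j$ of degree $O(\Delta)$,
\begin{equation}\label{area}
\sum_Q\int_{\Psi^{-1}(Q)}\int_{\prod_r(Z_{P_r}\cap\overline Q)}\mathcal J(x,\zeta)\,d\zeta\,dx\lesssim \Delta^j.
\end{equation}
Here $d\zeta$ is the product of the surface measures, and $\mathcal J$ is the absolute value of the determinant whose rows are $\bn(\zeta_r)^TD\Psi(x)$, $1\le r\le j$, and the rows of $D\Gamma'(x)$.

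We may take the $P_r$ squarefree, so that $\nabla P_r\ne0$ almost everywhere on $Z_{P_r}$. Likewise each component $\psi$ of $(\Psi,\Gamma')$ satisfies a squarefree polynomial equation $F_\psi(x,\psi(x))=0$ of bounded degree. For almost every $x$, the function $\psi$ is $C^1$ near $x$ and $\psi(x)$ is a simple root of $F_\psi(x,\cdot)$. We discard the exceptional $x$ and $\zeta_r$, and consider the map
\[
\Theta(x,\zeta_1,\dots,\zeta_j)=\big(\zeta_1-\Psi(x),\dots,\zeta_j-\Psi(x),\Gamma'(x)\big).
\]
Its domain and target both have dimension $jn+d-j$. Split the $r$th copy of $\R^n$ into the tangent space and the normal line of $Z_{P_r}$ at $\zeta_r$. This puts $D\Theta$ in block triangular form and shows that the Jacobian of $\Theta$ is $\mathcal J$.

The regions of integration in \eqref{area} are disjoint, and $\Theta$ maps them into $[-2,2]^{jn+d-j}$. By the area formula, it remains to see that each point $(y_1,\dots,y_j,y')$ has $O(\Delta^j)$ preimages at which $\mathcal J\ne0$. Such a preimage is determined by $x$. It gives a solution of the square polynomial system
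\[
F_\psi(x,s_\psi)=0\ \text{ for all }\psi,\qquad P_r(s'+y_r)=0\ \text{ for }1\le r\le j,\qquad s''=y',
\]
in the unknowns $x$ and $(s_\psi)_\psi=(s',s'')\in\R^n\times\R^{d-j}$. The solution is nondegenerate, because the roots $s_\psi$ are simple, $\nabla P_r\neq0$, and $\mathcal J\ne0$. By B\'ezout's theorem there are $O(\Delta^j)$ nondegenerate solutions.
\end{proof}

\section{Summing independent points}\label{sums}

Set $N=4n^4$. Condition \eqref{oberlin} says that a random point on the submanifold is unlikely to lie in a small convex set. We now show that a sum of $N$ such points is unlikely to lie in any small set.

\begin{lemma}\label{sum}
Suppose that a semialgebraic family satisfies \eqref{oberlin} uniformly. Let $b\in B$, and let $E\subset\R^d$ be measurable with $0<m:=\int_Ew_b\,dx<\infty$. Let $x_1,x_2,\dots$ be independent random points with density $m^{-1}w_b\mathbf 1_E$, and put $S=\Phi_b(x_1)+\dots+\Phi_b(x_N)$. Then for every Borel set $G\subset\R^n$,
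\begin{equation}\label{sumeq}
\PP(S\in G)\lesssim\big(|G|^\alpha/m\big)^{1/2},
\end{equation}
with a constant independent of $b$, $E$ and $G$.
\end{lemma}

\begin{proof}
By the outer regularity of Lebesgue measure we may assume that $G$ is open. By monotone convergence we may then assume that it is a finite union of cubes as in Section \ref{onevar}. Put $\tau=|G|^\alpha/m$. We may suppose $\tau<1$.

Take the matrices $A_Q$ from Lemma \ref{single}. For an integer $k\ge N$ to be chosen, apply Lemma \ref{key} to these matrices and to $\bx=(x_1,\dots,x_k)$. The law of $\bx$ is absolutely continuous, so the conclusion holds almost surely. Note that $x_{N+1},\dots,x_k$ do not occur in $S$.

For $I\subset\{1,\dots,k\}$ with $\#I=N$, let $\mathcal B_I$ be the event that, for some $Q$, no index in $I$ is good for $A_Q$. The definition \eqref{good} is symmetric under permutations of the sample, so all the $\mathcal B_I$ have the same probability. By Lemma \ref{key}, almost surely only $O(k^{2n^4+n^2})$ of them occur. Taking expectations and using $n\ge2$, we get
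\begin{equation}\label{bad}
\PP(\mathcal B_{\{1,\dots,N\}})\lesssim k^{2n^4+n^2}\binom kN^{-1}\lesssim k^{n^2-2n^4}\le k^{-2n^3}.
\end{equation}

For $1\le i\le N$, let $\mathcal G_i$ be the event that $S$ lies in a cube $Q\in\mathcal Q$ such that $i$ is good for $A_Q$. Freeze all the points $x_j$ with $j\ne i$. Then $S=\Psi(x_i)$, where $\Psi$ is a translate of $\Phi_b$. Also $\Gamma_i$ is now a fixed map with $O(k^{2n^2})$ components of bounded degree. By \eqref{good} and Lemma \ref{single}, the conditional probability of $\mathcal G_i$ is at most
\begin{equation}\label{goodprob}
\frac Cm\sum_Q|\det A_Q|^{-\alpha}\int_{\Psi^{-1}(Q)}J(A_Q\Psi,\Gamma_i)\,dx\lesssim\tau k^{2n^2d}\le\tau k^{2n^3}.
\end{equation}

If $S\in G$, then $\mathcal B_{\{1,\dots,N\}}$ or one of the $\mathcal G_i$ occurs. So \eqref{bad} and \eqref{goodprob} give
\[
\PP(S\in G)\lesssim k^{-2n^3}+\tau k^{2n^3}.
\]
The choice $k=N+\lceil\tau^{-1/(4n^3)}\rceil$ yields \eqref{sumeq}.
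\end{proof}

\section{Proof of the main theorem}\label{final}

Assume that \eqref{oberlin} holds uniformly. If $\alpha>1$, a covering by small cubes shows that every $\mu_b$ is zero. So let $0<\alpha\le1$. We prove \eqref{restriction} for all $q>2N=8n^4$, with $p'=q/\alpha$. Fix $b$ and define
\[
\mathcal Eg(y)=\int_{\R^d}e^{-2\pi iy\cdot\Phi_b(x)}g(x)w_b(x)\,dx.
\]

Let $E$, $m$ and $S$ be as in Lemma \ref{sum}, and put $V=m^{1/\alpha}$. By \eqref{sumeq}, $S$ has a density $h$, and
\[
\int_Gh\lesssim(|G|/V)^{\alpha/2}\quad\text{for all Borel sets }G.
\]
Taking $G$ to be a superlevel set of $h$ gives $\|h\|_{L^{r,\infty}}\lesssim V^{-1/r'}$, where $r'=2/\alpha$. Since $\|h\|_1=1$, it follows that
\[
\|h\|_s\lesssim V^{-1/s'}\qquad(2/\alpha<s'<\infty).
\]
For $q>2N$ we may take $s'=q/(\alpha N)$, and then $s<2$. By independence, $\widehat h=(m^{-1}\mathcal E\mathbf 1_E)^N$. The Hausdorff--Young inequality now gives
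\[
\|\mathcal E\mathbf 1_E\|_{q/\alpha}=m\,\|\widehat h\|_{s'}^{1/N}\lesssim m\,V^{-\alpha/q}=m^{1/q'}.
\]
Thus $\mathcal E$ is of restricted type $(q',q/\alpha)$ with respect to $w_b\,dx$ for every $q>2N$, uniformly in $b$. This range is open, and in it $q'<2<q/\alpha$. By the Marcinkiewicz interpolation theorem in the form due to Stein and Weiss, $\mathcal E$ maps $L^{q'}(w_b\,dx)$ to $L^{q/\alpha}(\R^n)$ in the same range. Duality gives \eqref{restriction}.

For the converse, let $K$ be compact and convex. Enlarging it slightly, we may assume $|K|>0$. By John's theorem, some affine map $\xi\mapsto A\xi+z$ with $|\det A|^{-1}\lesssim|K|$ sends $K$ into $[-1,1]^n$. Let $\varphi$ be a Schwartz function equal to $1$ on that cube, and take $\widehat f(\xi)=\varphi(A\xi+z)$. Then \eqref{restriction} gives
\[
\mu_b(K)^{1/q}\lesssim\|f\|_p\lesssim|K|^{1/p'},
\]
which is \eqref{oberlin}. This proves Theorem \ref{main}. \qed

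\medskip
We turn to Corollary \ref{cor}. The weight \eqref{affine} is semialgebraic in $x$ and the coefficients of $\Phi$. So it suffices to know that \eqref{oberlin} holds with $\alpha=d/\kappa$ and a constant that depends only on the dimensions and the degree. This inequality is due to Gressman \cite{Gr19}. We give a short proof for the normalization used here.

The weight has two covariance properties:
\[
w_{A\Phi+z}=|\det A|^{d/\kappa}w_\Phi,\qquad w_{\Phi\circ\psi}=(w_\Phi\circ\psi)\,|\det D\psi|,
\]
where $\psi$ is a $C^n$ local diffeomorphism. The first is clear. For the second, note that if a tuple attaining $\kappa$ contains a multiindex $\beta$, then it contains every nonzero multiindex of smaller order. The terms of the chain rule that involve higher derivatives of $\psi$ can therefore be removed by column operations. So $\psi$ may be replaced by its linearization, for which the identity follows by homogeneity.

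By the first property and John's theorem, we need only bound $\int_\Omega w_\Phi$ uniformly in $R>0$, where
\[
\Omega=[-R,R]^d\cap\Phi^{-1}([-1,1]^n).
\]
The Yomdin--Gromov lemma \cite{Bu} states that a semialgebraic subset of the unit cube is the union of the images of finitely many maps of $C^n$ norm at most $1$, defined on open unit cubes of dimension at most that of the set. The number of maps depends only on the dimensions and on the number and degrees of the defining polynomials. Apply this to $\{(x/R,\Phi(x)):x\in\Omega\}$. Up to a null set, $\Omega$ is then covered by the images of boundedly many maps $\psi:(0,1)^d\to\Omega$ with $\|\Phi\circ\psi\|_{C^n}\lesssim1$. By the second property,
\[
\int_\Omega w_\Phi\,dx\le\sum_\psi\int_{\{\det D\psi\ne0\}}w_{\Phi\circ\psi}\,dx\lesssim1.
\]
Corollary \ref{cor} now follows from Theorem \ref{main}. \qed

\end{document}
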